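\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\HH{\mathcal{H}}

\title{A short proof of the linear bound for sparse Thue inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an irreducible integral binary form $F$ of degree $n\geq 3$ with $s+1$ nonzero coefficients. A theorem of Bengoechea states that $|F(x,y)|\leq m$ has $\ll sm^{2/n}$ integer solutions when the discriminant of $F$ is large in terms of $n$. We give a short proof of this bound, elementary apart from the classical Thue--Siegel principle. The proof needs no hypothesis on the discriminant, so it gives the bound conjectured by Mueller and Schmidt for all such forms.
\end{abstract}
\maketitle

\section{Introduction}

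Throughout, $F(x,y)\in\Z[x,y]$ is a form of degree $n\geq 3$ which is irreducible over $\mathbb{Q}$ and has $s+1$ nonzero coefficients. By Thue's theorem \cite{Thue}, only finitely many pairs of integers satisfy
\begin{equation}\label{ineq}
|F(x,y)|\leq m.
\end{equation}
For fixed $F$ and growing $m$, their number has order of magnitude $m^{2/n}$, as Mahler \cite{Mah} showed. The problem is to make the dependence on $F$ as weak as possible. All constants implied by $\ll$ in this paper are absolute and effective.

Schmidt \cite{Sch} bounded the number of solutions by $\ll (ns)^{1/2}m^{2/n}(1+\log m^{1/n})$. Mueller and Schmidt \cite{MS} then obtained
$$
\ll s^2m^{2/n}(1+\log m^{1/n}),
$$
and conjectured that $s^2$ can be lowered to $s$ and that the logarithm can be dropped. Thunder \cite{T2} removed the logarithm at the price of a constant depending on $n$. Saradha and Sharma \cite{SS} reduced the factor $s^2$ under conditions on the exponents or on the coefficients. Akhtari and Bengoechea \cite{AB} found $\ll s$ primitive solutions when $n\geq s^2$ and $m$ is small compared with the discriminant $D(F)$. The closest work to ours is that of Bengoechea, whose main theorem \cite[Theorem 1.1]{Ben} is the following statement under the additional hypothesis $|D(F)|>(n(n-1))^{8n(n-1)}$.

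\begin{thm}\label{main}
Let $F\in\Z[x,y]$ be a form of degree $n\geq 3$, irreducible over $\mathbb{Q}$, with $s+1$ nonzero coefficients. For every $m\geq 1$, the number of integer solutions of \eqref{ineq} is
$$\ll s\,m^{2/n}.$$
\end{thm}

The argument in \cite{Ben} refines the method of Bombieri and Schmidt \cite{BS}. It relies on a root selection lemma from \cite{MS}, on an analysis of several sets of exceptional solutions, and, for large $m$, on a theorem of Thunder on Schmidt's conjecture. It first produces a bound linear in $n$. The factor $n$ is then absorbed by the discriminant, on passing to sublattices of prime index $p\asymp m^{2/n}|D(F)|^{-1/(n(n-1))}$. (Such a prime exists only when this quantity is bounded below, so that step does not apply when $|D(F)|$ is very large compared with $m$. Our proof includes this range.)

We use none of these tools. Instead we observe that all but $2s+2$ roots of $F(x,1)$ make such wide angles with the real axis that their joint effect is a factor of at most $e^n$. This costs no more than multiplying $m^{1/n}$ by a constant. The remaining roots are treated by a single double count of lattice points in parallelograms. Beyond textbook facts, the only result we quote is the Thue--Siegel principle, which deals with the very large solutions; a result of this type serves the same purpose in \cite{Ben}.

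Several ingredients are borrowed. The idea of bounding a product over the roots from below by a minimal height, and then summing over the solutions, is due to Bombieri and Schmidt \cite{BS}; see \cite{Ch} for a recent version. The division into three ranges follows \cite{MS}, and our treatment of large solutions is a crude form of that in \cite{LM} and \cite{BS}. The height we use, its comparison under real and integral substitutions, and the covering of solutions by convex bodies appear in Thunder's work \cite{T2,T3}. The angular equidistribution of the roots of a sparse polynomial is classical (see \cite{Hay,Hru}), and a different count of roots in sectors was applied to large solutions in \cite{SS}. We prove the versions that we need.

\section{Preliminaries}

\subsection{Primitive points}

A point $(x,y)\in\Z^2$ is \emph{primitive} if $\gcd(x,y)=1$. The next lemma is standard.

\begin{lemma}\label{convex}
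A bounded convex set of area $V$, symmetric about the origin, contains at most $2+2V$ primitive points. In particular, for $\alpha\in\mathbb{C}$ and $X,Y>0$, at most $2+8XY$ primitive points satisfy $|x-\alpha y|\leq X$ and $|y|\leq Y$.
\end{lemma}

\begin{proof}
Distinct primitive points lie on distinct rays from the origin. Suppose that the set contains more than two of them, and order them cyclically by their arguments. By symmetry, consecutive rays make an angle less than $\pi$. So each pair of consecutive points spans with the origin a triangle of area at least $1/2$. These triangles lie in the set and do not overlap, which gives the first claim. The second follows on taking the parallelogram $|x-(\operatorname{Re}\alpha)y|\leq X$, $|y|\leq Y$.
\end{proof}

\subsection{The arguments of the roots}

Write
$$
F(x,y)=a_n(x-\alpha_1y)\cdots(x-\alpha_ny).
$$
The $\alpha_i$ are nonzero because $F$ is irreducible. Put $\sigma_i=|\sin\arg\alpha_i|$ and number the roots so that $\sigma_1\leq\dots\leq\sigma_n$. The distance from a real number $x$ to the line $\R\alpha_i$ is $\sigma_i|x|$, so
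\begin{equation}\label{angle}
|x-\alpha_iy|\geq\sigma_i|x|\qquad(x,y\in\R).
\end{equation}
From now on, $k=\min(n,2s+2)$.

\begin{lemma}\label{sector}
We have $\prod_{i>k}\sigma_i\geq e^{-n}$.
\end{lemma}

\begin{proof}
Let $f(z)=F(z,1)$, and take $0<\theta<\pi/2$ with $\sin\theta$ different from every $\sigma_i$. On each of the rays $\arg z=\pm\theta$, the real part of $f(z)$ is a polynomial in $|z|$ with at most $s+1$ terms and nonzero constant term. By Descartes' rule of signs it has at most $s$ positive zeros. These cut the ray into at most $s+1$ pieces, on each of which $f$ is nonzero and stays in the closed right or the closed left half-plane. Hence the net change of $\arg f$ along any segment of the ray is at most $(s+1)\pi$ in absolute value. Along the arc $|z|=\rho$, $|\arg z|\leq\theta$, the change of $\arg f$ tends to $2n\theta$ as $\rho\to\infty$. By the argument principle, $f$ has at most $n\theta/\pi+s+1$ roots with $|\arg z|<\theta$.

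The same holds for $f(-z)$. Since $2\theta/\pi\leq\sin\theta$, at most $n\sin\theta+2s+2$ of the $\sigma_i$ are less than $\sin\theta$. Letting $\sin\theta$ decrease to $\sigma_i$, we get $i\leq n\sigma_i+2s+2$; this is trivially true also when $\sigma_i=1$. Thus $\sigma_i\geq(i-k)/n$ for $k<i\leq n$, and
$$
\prod_{i>k}\sigma_i^{-1}\leq\frac{n^{n-k}}{(n-k)!}\leq e^n.\qedhere
$$
\end{proof}

\subsection{Height and equivalent forms}

The \emph{height} of a form $G=\prod_{i=1}^n(b_ix+c_iy)$ is
$$
\HH(G)=\prod_{i=1}^n\bigl(|b_i|^2+|c_i|^2\bigr)^{1/2}.
$$
It does not depend on the factorization, and it is at least the Mahler measure $M(G)=\prod_i\max(|b_i|,|c_i|)$. For a real $2\times2$ matrix $B$ put $F_B(\bm x)=F(B\bm x)$. The forms $F_U$ with $U\in\mathrm{GL}_2(\Z)$ are called \emph{equivalent} to $F$. We write $|\bm x|$ for the Euclidean length of $\bm x\in\R^2$.

\medskip
\noindent\textbf{Definition of $H$ and $\|\bm x\|$.} There are finitely many integral forms of degree $n$ and bounded height. We can therefore fix $U\in\mathrm{GL}_2(\Z)$ for which $\HH(F_U)$ is least. We put
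$$
H=\HH(F_U)\geq1,\qquad\|\bm x\|=|U^{-1}\bm x|.
$$

\begin{lemma}\label{height}
If $B$ is a real matrix of determinant $\pm1$, then $H\leq2^n\HH(F_B)^2$.
\end{lemma}

\begin{proof}
The lattice $B^{-1}\Z^2$ has determinant $1$. By Lagrange reduction it has a basis $\bm p,\bm q$ with $|\bm p|\leq|\bm q|$ and $|\bm p||\bm q|\leq2/\sqrt3<\sqrt2$. The number $F_B(\bm p)$ is a nonzero integer, and the form $F_B(x\bm p+y\bm q)$ is equivalent to $F$. Applying the Cauchy--Schwarz inequality to each linear factor of $F_B$, we find
$$
1\leq\HH(F_B)\,|\bm p|^n,\qquad H\leq\HH(F_B)\,(\sqrt2\,|\bm q|)^n.
$$
The product of these inequalities gives the lemma.
\end{proof}

\subsection{The Thue--Siegel principle}

We quote the principle from Bombieri and Schmidt \cite[p.~74]{BS}, who base it on \cite{BM}. It is also restated in \cite[Section 4]{SS}.

\begin{lemma}\label{TS}
Let $G\in\Z[x,y]$ be an irreducible form of degree $n\geq3$ and let $\beta$ be a root of $G(x,1)$. For $0<a<b<1$ put
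$$
\lambda=\frac{\sqrt{2(n+a^2)}}{1-b},\qquad
\delta=\frac{2(b^2-a^2)}{(n-1)(n+a^2)},\qquad
E=4\bigl(e^{n/2}M(G)\bigr)^{1/a^2},
$$
and suppose that $\lambda<n$. Call a reduced fraction $u/v$, of height $h=\max(|u|,|v|)$, a very good approximation to $\beta$ if $|\beta-u/v|<(Eh)^{-\lambda}$. Then the heights $h,h'$ of any two very good approximations to $\beta$ satisfy
$$
\log(Eh')\leq\delta^{-1}\log(Eh).
$$
\end{lemma}

We take $a=1/100$ and $b=1/50$. Then, for all $n\geq3$,
\begin{equation}\label{param}
\lambda<0.85\,n,\qquad\delta^{-1}\ll n^2,\qquad4\leq E\leq4\bigl(2^nM(G)\bigr)^{10^4}.
\end{equation}

\section{Strategy for Theorem \ref{main}}

Let $m\geq1$ be a real number, and put
$$
\mu=8m^{1/n},\qquad Q=2^nH,\qquad c=10^6.
$$

\noindent\textbf{Definition of small, medium and large solutions.} A solution $\bm x=(x,y)\in\Z^2$ of \eqref{ineq} is
$$
\begin{array}{ll}
\text{small}&\text{if }\min(|x|,|y|)\leq\mu,\\[2pt]
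\text{large}&\text{if }\|\bm x\|>\mu Q^c,\\[2pt]
\text{medium}&\text{if it is neither small nor large.}
\end{array}
$$

\begin{prop}\label{psmall}
There are $\ll s\mu^2$ small solutions.
\end{prop}

\begin{prop}\label{pmedium}
There are $\ll s\mu^2$ primitive medium solutions.
\end{prop}

\begin{prop}\label{plarge}
There are $\ll s\mu^2$ primitive large solutions.
\end{prop}

Together these show that \eqref{ineq} has $\ll sm^{2/n}$ primitive solutions for every real $m\geq1$. A nonzero solution with $\gcd(x,y)=d$ is $d$ times a primitive solution of $|F|\leq m/d^n$, and then $m/d^n\geq1$. So the total number of solutions is
$$
\ll1+\sum_{d\geq1}\frac{s\,m^{2/n}}{d^2}\ll s\,m^{2/n},
$$
which is Theorem \ref{main}. The next three sections prove the three propositions.

\section{Small solutions, proof of Proposition \ref{psmall}}

By \eqref{angle} and Lemma \ref{sector}, every solution satisfies
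$$
|x|^{n-k}\prod_{i\leq k}|x-\alpha_iy|\leq e^nm<\mu^n.
$$
Hence $x$ is within distance $\mu$ of one of the numbers $0,\alpha_1y,\dots,\alpha_ky$. For each $y$ this leaves at most $(k+1)(2\mu+1)$ values of $x$. So at most $(k+1)(2\mu+1)^2\ll s\mu^2$ solutions have $|y|\leq\mu$. The same argument for the form $F(y,x)$ counts those with $|x|\leq\mu$.\qed

\section{Medium solutions, proof of Proposition \ref{pmedium}}

For a medium solution $(x,y)$, we measure how well $x/y$ approximates $\alpha_i$ by
$$
w_i=\frac{\mu^2}{|y|\,|x-\alpha_iy|}.
$$

\begin{lemma}\label{weight}
Every medium solution satisfies $\prod_{i\leq k}\max(1,w_i)\geq Q^{1/2}$.
\end{lemma}

\begin{proof}
Denote the product by $W$. Since $|xy|>\mu^2$, inequality \eqref{angle} gives $\max(1,w_i)\leq1/\sigma_i$ for $i>k$. So $\prod_{i\leq n}\max(1,w_i)\leq e^nW$ by Lemma \ref{sector}. The matrix
$$
B=\begin{pmatrix}x/\mu&\mu/y\\ y/\mu&0\end{pmatrix}
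$$
has determinant $-1$, and
$$
F_B(X,Y)=a_n\prod_{i=1}^n\Bigl(\frac{x-\alpha_iy}{\mu}\,X+\frac{\mu}{y}\,Y\Bigr).
$$
Therefore
$$
\HH(F_B)^2=\frac{F(x,y)^2}{\mu^{2n}}\prod_{i=1}^n(1+w_i^2)\leq\Bigl(\frac{2e^2}{64}\Bigr)^nW^2\leq4^{-n}W^2.
$$
By Lemma \ref{height}, $Q=2^nH\leq4^n\HH(F_B)^2\leq W^2$.
\end{proof}

\begin{lemma}\label{window}
For every $Z>0$, at most $36k\mu^2$ primitive medium solutions satisfy $Z<|y|\leq ZQ$.
\end{lemma}

\begin{proof}
For $i\leq k$ and $t>0$, let $P_i(t)$ be the set of primitive points with
$$
|y|\leq t,\qquad|x-\alpha_iy|\leq\mu^2/t.
$$
By Lemma \ref{convex}, $|P_i(t)|\leq2+8\mu^2\leq9\mu^2$. Let $\bm x$ be one of the solutions to be counted. It belongs to $P_i(t)$ exactly when $|y|\leq t\leq w_i|y|$. As $[Z,ZQ^2]$ contains the interval from $|y|$ to $Q|y|$, we have
$$
\sum_{i\leq k}\int_Z^{ZQ^2}\mathbf 1_{P_i(t)}(\bm x)\,\frac{dt}{t}
\geq\sum_{i\leq k}\min\bigl(\log Q,\ \log\max(1,w_i)\bigr)\geq\frac12\log Q.
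$$
The last step is clear if some term equals $\log Q$, and otherwise it is Lemma \ref{weight}. Summing over $N$ such solutions gives
$$
\frac N2\log Q\leq\sum_{i\leq k}\int_Z^{ZQ^2}|P_i(t)|\,\frac{dt}{t}\leq18k\mu^2\log Q.\qedhere
$$
\end{proof}

All medium solutions lie in the ellipse $\|\bm x\|\leq\mu Q^c$. Let $Y$ be the maximum of $|y|$ on this ellipse, and consider the part of the ellipse where $|y|\leq YQ^{-2c}$. The area-preserving map $U^{-1}$ takes this part to the intersection of a disc of radius $\mu Q^c$ with a central strip of half-width $\mu Q^{-c}$. Its area is thus at most $4\mu^2$, and by Lemma \ref{convex} it contains $\ll\mu^2$ primitive points. The remaining range $YQ^{-2c}<|y|\leq Y$ is covered by $2c$ applications of Lemma \ref{window}. Since $k\leq2s+2$, Proposition \ref{pmedium} follows.\qed

\section{Large solutions, proof of Proposition \ref{plarge}}

Let $G=F_U$, so that $M(G)\leq\HH(G)=H$. We have to count the primitive points $(u,v)$ with
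$$
|G(u,v)|\leq m,\qquad r:=\sqrt{u^2+v^2}>\mu Q^c.
$$
Let $\beta_1,\dots,\beta_n$ be the roots of $G(x,1)$. This polynomial has as many real roots as $F(x,1)$, hence at most $2s$ by Descartes' rule. We attach each solution to a real root, and then show that $\ll\mu^2$ solutions are attached to any one root.

\subsection{Approximation to a real root}

Put $\ell_i(x,y)=(x-\beta_iy)/\sqrt{1+|\beta_i|^2}$, so that $G=\pm H\ell_1\cdots\ell_n$. For a solution $(u,v)$ as above, let $\varepsilon_i=|\ell_i(u,v)|/r\leq1$. Then $\varepsilon_1\cdots\varepsilon_n\leq m/r^n$. The coefficient vectors of the $\ell_i$ have length $1$, so
$$
|\det(\ell_i,\ell_j)|\leq\min(1,\varepsilon_i+\varepsilon_j);
$$
for the second bound, rotate the coordinates so that $(u,v)$ becomes $(r,0)$. Choose $i$ with $\varepsilon_i$ least, and attach $(u,v)$ to $\beta_i$. The discriminant of $G$ is a nonzero integer, whence
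\begin{equation}\label{disc}
1\leq|D(G)|^{1/2}=H^{n-1}\prod_{j<l}|\det(\ell_j,\ell_l)|\leq(2H)^n\prod_{j\neq i}\varepsilon_j.
\end{equation}
Multiplying by $\varepsilon_i$, we obtain
\begin{equation}\label{eps}
\varepsilon_i\leq\frac{(2H)^nm}{r^n}=\Bigl(\frac{H\mu}{4r}\Bigr)^n<(2H)^{-n}.
\end{equation}
On the other hand, \eqref{disc} shows that $\varepsilon_j\geq(2H)^{-n}$ for all $j\neq i$. Complex conjugate roots give equal values of $\varepsilon_j$, so $\beta_i$ is real.

Now fix a real root $\beta=\beta_i$. Interchanging the two variables replaces $\beta$ by $1/\beta$ and preserves $\HH(G)$, $r$ and $\varepsilon_i$, so we may assume that $|\beta|\leq1$. For a solution attached to $\beta$, \eqref{eps} gives
$$
|u-\beta v|\leq\sqrt2\,r\varepsilon_i\leq\frac r3\Bigl(\frac{H\mu}{r}\Bigr)^n\leq\frac r3.
$$
Hence $r\leq|u|+|v|\leq2|v|+r/3$. So $|v|\geq r/3$, and
\begin{equation}\label{approx}
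\Bigl|\beta-\frac uv\Bigr|\leq\Bigl(\frac{H\mu}{r}\Bigr)^n.
\end{equation}

\subsection{Solutions with $r\leq(\mu Q)^c$}

Let $R=2^j\mu Q^c$ with $j\geq0$. By \eqref{approx} and $n\geq3$, a solution attached to $\beta$ with $R<r\leq2R$ satisfies $|v|\leq2R$ and $|u-\beta v|\leq2R(H\mu/R)^3$. By Lemma \ref{convex}, the number of these solutions is at most
$$
2+32H^3\mu^3/R\ll1+2^{-j}\mu^2.
$$
The range $\mu Q^c<r\leq(\mu Q)^c$ requires $\ll\log\mu$ values of $j$. It therefore contains $\ll\log\mu+\mu^2\ll\mu^2$ solutions attached to $\beta$.

\subsection{Solutions with $r>(\mu Q)^c$}

In this range $H\mu<r^{1/10}$, and $E<r^{1/20}$ by \eqref{param}. The height $h$ of $u/v$ satisfies $r/\sqrt2\leq h\leq r$, so $r\leq Eh<r^{1.05}$. Since $1.05\cdot0.85<0.9$, we deduce from \eqref{approx} and \eqref{param} that
$$
\Bigl|\beta-\frac uv\Bigr|\leq r^{-0.9n}<(Eh)^{-\lambda}.
$$
Thus $u/v$ is a very good approximation to $\beta$. Take $N$ distinct fractions $u_j/v_j$ arising in this way, ordered so that $r_1\leq\dots\leq r_N$. Lemma \ref{TS} and \eqref{param} give $\log r_N\ll n^2\log r_1$. Moreover,
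$$
\frac1{r_jr_{j+1}}\leq\Bigl|\frac{u_j}{v_j}-\frac{u_{j+1}}{v_{j+1}}\Bigr|\leq2r_j^{-0.9n}.
$$
As $r_j^{0.4n-1}\geq r_j^{0.2}\geq2$, this implies $r_{j+1}\geq r_j^{n/2}$. Consequently $(n/2)^{N-1}\ll n^2$, and so $N\ll1$. Each fraction comes from two primitive points.

In all, $\ll\mu^2$ primitive large solutions are attached to each of the at most $2s$ real roots. This proves Proposition \ref{plarge} and completes the proof of Theorem \ref{main}.\qed

\end{document}
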